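\documentclass{article}
\usepackage{latexsym,amsmath,amssymb}

\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}
\newtheorem{Theorem}{Theorem}
\newtheorem{Definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}

\begin{document}

\title{On time-periodic spherically symmetric solutions of the Einstein-Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct relativistic gaseous stars which pulsate periodically for all time. They are spherically symmetric solutions of the Einstein-Euler equations with a physical vacuum boundary. At an equilibrium of finite radius, every linear oscillation which satisfies two non-resonance conditions and a transversality condition is, for every small amplitude, the first approximation of an exactly periodic solution. No Diophantine condition is assumed, and the adiabatic exponent $\gamma>1$ is arbitrary. For a class of equations of state containing that of neutron stars, the conditions hold for all oscillating modes at all but countably many central densities. On a finite time interval no condition is needed. This removes the assumption that $\gamma/(\gamma-1)$ be an integer from a theorem of T. Makino.
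\end{abstract}

{\it Key Words and Phrases.} Einstein-Euler equations, Stellar pulsation, Time-periodic solutions, Vacuum boundary, Small divisors, Nash-Moser theorem

{\it 2020 Mathematics Subject Classification Numbers.} 35B10, 35L72, 35Q75, 35R35, 37K55, 83C05, 85A30

\section{Introduction}

T. Makino \cite[Theorem 1]{M16} justified the linear theory of radial pulsations of a relativistic gaseous star in the following sense. Take an equilibrium of finite radius and a time-periodic mode $Y_1$ of the linearized equation. Then for each $T>0$ and $|\ep|\leq\ep_0(T)$ the Einstein-Euler equations have a solution whose area radius is
\begin{equation}
R=r(1+\ep Y_1+O(\ep^2))\qquad\mbox{for}\quad 0\leq t\leq T. \label{goal}
\end{equation}
The adiabatic exponent $\gamma\in(1,2)$ at the vacuum is required to make $\gamma/(\gamma-1)$ an integer.

This requirement excludes neutron stars, for which $\gamma=5/3$. Its removal is posed as an open problem in \cite{M17}, and is achieved there for $\gamma$ sufficiently close to $1$. For Newtonian stars J. Jang \cite{Jang} justified the linear approximation without such a requirement, on long but finite time intervals. Concerning the local theory of the relativistic vacuum boundary, see \cite{DIT} for a flat background and the announcement \cite{DS} for the spherically symmetric Einstein-Euler system. To our knowledge it has remained open whether a small pulsation can persist for ever. The equations are quasilinear and the star is bounded, so that no dispersion opposes the formation of shocks. (For the analogous question in plane gas dynamics without vacuum and gravity, see \cite{TY}.)

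In this article we deal with both restrictions. Theorem 1 gives (\ref{goal}) for all $\gamma>1$. Theorem 2 gives {\it exactly periodic} solutions, hence $T=\infty$, for all $\gamma>1$ and all small $\ep$. There the frequency and the reference equilibrium are corrected by $O(\ep^2)$, and the conditions (N1)--(N3) of Section 7 are assumed. Theorem 3 shows that these conditions fail for at most countably many central densities if $4/3<\gamma<2$ and $dP/d\rho$ has a positive limit as $\rho\to\infty$.

We borrow several ideas. The equations, the variable $x$ and the use of Hamilton's version of the Nash-Moser theorem come from \cite{M16}. Changes of variables which reduce a quasilinear small divisor problem to constant principal coefficients appear in \cite{PT}. For linear wave operators on the circle such a reduction is carried out in \cite{BFPT}, and by means of null coordinates in \cite{CS}. Section 6 gives a version of the latter with two singular end points. Keeping a rotation number fixed by adjusting a parameter is M. Herman's method, see \cite{Bost}. Badly approximable frequencies are used for semilinear equations in \cite{Bambusi}, and the construction in the Appendix is in the manner of \cite{Schmidt}.

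\section{The evolution equations in variational form}

The speed of light and the constant of gravitation are set equal to $1$. We write $[X]_k$ for a convergent series $\sum_{j\geq k}a_jX^j$. Throughout we make the two assumptions of \cite{M16}, except that $\gamma<2$ is not required:\\

(A0)\hspace{5mm}{\bf The pressure $P$ is analytic in the density $\rho>0$, with $P>0$ and $0<dP/d\rho<1$.}\\

(A1)\hspace{5mm}{\bf Near $\rho=0$ we have $P=A\rho^{\gamma}(1+[\rho^{\gamma-1}]_1)$, where $A>0$, $\gamma>1$.}\\

The independent variables are the time $t$ and the enclosed mass $m\in[0,m_+]$. The unknowns are the area radius $R$ and the velocity $V$. Put
$$\nu=\frac{1}{\gamma-1},\qquad \mathcal{D}=4\pi R^2\frac{\pa}{\pa m},\qquad \frac1\rho=\mathcal{D}R,\qquad u=\int_0^{P}\frac{dP}{\rho+P},$$
$$\sigma=\Big(1+\frac P\rho\Big)e^{-u},\qquad \kappa=1-\frac{2m}{R},\qquad \Gamma=\sqrt{\kappa+V^2}.$$
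By \cite[Section 2]{M16} the spherically symmetric Einstein-Euler equations reduce to
\begin{subequations}\label{E}
\begin{align}
R_t&=\sigma V, \label{E1}\\
e^uV_t&=PV\mathcal{D}V-\frac{m}{R^2}-4\pi RP-\Gamma^2\Big(1+\frac P\rho\Big)^{-1}\mathcal{D}P. \label{E2}
\end{align}
\end{subequations}
We have multiplied the time of \cite{M16} by a constant, so that $t$ is the proper time on the surface. The metric inside the star is
$$ds^2=e^{-2u}dt^2-\Gamma^{-2}(dR-e^{-u}Vdt)^2-R^2g_{S^2}.$$
For its junction with the Schwarzschild metric see \cite[Supplementary Remark 4]{M16}.

We need a Lagrangian for (\ref{E}). Reduced variational principles for self-gravitating matter have been studied before, e.g. in \cite{KM}. The following one can be checked directly.

\begin{Proposition}\label{Plag}
Define $V$ by (\ref{E1}). Then (\ref{E2}) is the Euler-Lagrange equation of
$$\iint\fL\,dm\,dt,\qquad \fL=\frac1\kappa\sqrt{\kappa\sigma^2+R_t^2}.$$
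\end{Proposition}

Proof. Regard $\fL$ as a function of $R_t$, $\upsilon=1/\rho=4\pi R^2R_m$ and $\kappa$. Since $d\sigma/d\upsilon=Pe^{-u}$, we have
$$\fL_{R_t}=\frac{V}{\kappa\Gamma},\qquad \fL_{\upsilon}=\frac{Pe^{-u}}{\Gamma},\qquad \fL_\kappa=\sigma\Big(\frac{1}{2\kappa\Gamma}-\frac{\Gamma}{\kappa^2}\Big).$$
The Euler-Lagrange equation is
\begin{equation}
\pa_t\Big(\frac{V}{\kappa\Gamma}\Big)-\frac{2m}{R^2}\fL_\kappa+\mathcal{D}\Big(\frac{Pe^{-u}}{\Gamma}\Big)=0. \label{EL}
\end{equation}
As $\kappa_t=2m\sigma V/R^2$, the first two terms add up to $\Gamma^{-3}(V_t+\sigma m/R^2)$. As $\mathcal{D}\kappa=-8\pi R+2m/(\rho R^2)$, the third term is
$$\frac{e^{-u}}{\Gamma^3}\Big(\Gamma^2\Big(1+\frac P\rho\Big)^{-1}\mathcal{D}P-PV\mathcal{D}V+4\pi RP-\frac P\rho\frac{m}{R^2}\Big).$$
Multiplying the sum by $e^u\Gamma^3$ we obtain (\ref{E2}). $\square$

\section{The family of equilibria}

Equilibria $R=r$, $V=0$ are the solutions of the Tolman-Oppenheimer-Volkoff equations
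\begin{equation}
\frac{dm}{dr}=4\pi r^2\rho,\qquad \frac{du}{dr}=-\frac{m+4\pi r^3P}{r(r-2m)},\qquad m(0)=0,\quad u(0)=\mu. \label{TOV}
\end{equation}
The parameter $\mu$ is an increasing analytic function of the central density. As in \cite{M16}, the equilibrium is called {\it short} if $u$ reaches $0$ at a finite radius $r_+$, with mass $m_+<r_+/2$. Let $\fM$ be the set of $\mu$ for which this happens. For $\mu\in\fM$ we put
\begin{equation}
\xi=\int_0^r\frac{e^u\,dr}{\sqrt{\kappa\, dP/d\rho}},\qquad \xi_+=\xi(r_+),\qquad \theta=\frac{\pi\xi}{\xi_+},\qquad x=\sin^2\frac\theta2. \label{x}
\end{equation}
Thus $\xi_+$ is the time which sound takes from the center to the surface. We regard the quantities $r,m,\bar u,\bar\rho$ of the equilibrium as functions of $(x,\mu)$.

\begin{Definition}
A function of $(x,\mu)$ is of class $\cO$ if it is analytic for $0\leq x<1$ and, near each point $(1,\mu_0)$, is a convergent power series in $1-x$, $(1-x)^{\nu+1}$ and $\mu-\mu_0$. Further variables may be present, on the same footing as $\mu$.
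\end{Definition}

The class $\cO$ is preserved by $(1-x)\pa_x$.

\begin{Proposition}\label{Peq}
The set $\fM$ is open, and $r_+,m_+,\xi_+$ are analytic on it. The functions
$$r^2/x,\qquad (r^2)_x,\qquad m/r^3,\qquad \bar u/(1-x),\qquad \bar\rho/(1-x)^{\nu}$$
are of class $\cO$ and are positive for $0\leq x\leq1$.
\end{Proposition}

For fixed $\mu$ the expansion at the surface is known, see \cite[Section 2]{M17}.\\

Proof. With $s=r^2$ the equations read
$$\frac{m}{r^3}=4\pi\int_0^1\rho(u(s\eta^2))\eta^2d\eta,\qquad \frac{du}{ds}=-\frac{m/r^3+4\pi P}{2(1-2s\,m/r^3)}.$$
Their integrated form is a contraction on bounded holomorphic functions of $(s,\mu)$ in a small polydisc. So $u$ and $m/r^3$ are analytic in $(r^2,\mu)$ near the center. By (\ref{x}), the same holds for $\xi/r$, which is positive.

Away from the center we use $u$ as the independent variable. By (A1) we have $\rho=u^\nu[u]_0$, $P=U[u]_0$ and $dP/d\rho=u[u]_0$, where $U=u^{\nu+1}$ and the three series have positive constant terms. Hence for small $u$
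$$\frac{dr}{du}=F_1(u,U,r,m),\qquad \frac{dm}{du}=u^\nu F_2(u,U,r,m),$$
with $F_1,F_2$ analytic and negative. The right-hand sides are continuous in $u\geq0$ and analytic in $(r,m)$. Therefore $\fM$ is open and $r_+,m_+$ are analytic.

Now integrate from $u=0$. The monomials $u^iU^j$ and $u^\nu u^iU^j$ become $u^{i+1}U^j$ and $u^iU^{j+1}$, multiplied by numbers in $(0,1]$. So the integral equations define a contraction in the Banach algebra of absolutely convergent series in $(u,U,\mu-\mu_0)$ on a small polydisc. Thus $m$ and $(r_+-r)/u$ are such series. By (\ref{x}), so is $(\xi_+-\xi)/\sqrt u$. Consequently $\xi_+$ is analytic, and $1-x=uF(u,U,\mu)$ with $F$ analytic and positive. The map $(u,U)\mapsto(uF,UF^{\nu+1})$ has an analytic local inverse, which expresses $u$ and $U$ by $1-x$ and $(1-x)^{\nu+1}$. All the assertions follow. $\square$

\section{The equation for perturbations}

We use the notations $\bT=\bR/2\pi\bZ$ and
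$$w=x^{3/2}(1-x)^\nu,\qquad \chi=\frac{dx}{d\theta}=\frac12\sin\theta,\qquad \chi^2=x(1-x),$$
$$D=\chi^2\pa_x=\chi\pa_\theta,\qquad \tilde Dh=\frac1w\pa_x(\chi^2wh)=Dh+\Big(\frac52(1-x)-(\nu+1)x\Big)h,$$
$$\Lambda=\tilde D\pa_x,\qquad (h|h')=\int_{\bT}\int_0^1h\,\overline{h'}\,w\,dx\,dt.$$

When $\nu$ is not an integer the equilibrium is not smooth at $x=1$, but it does admit any number of derivatives $D$. This suggests the following spaces.

\begin{Definition}
$\cA=\cA^0$ is the space of smooth functions on $\bT\times(0,1)$ for which all the norms $\|h\|_n=\max_{i+j\leq n}\sup|\pa_t^iD^jh|$ are finite. $\cA^l$ is the space of $h$ with $h,\pa_xh,\dots,\pa_x^lh\in\cA$, graded by the sum of the norms of these functions. $\cA^l_e$ is the subspace of functions even in $t$.
\end{Definition}

The symbol $\|h\|_n$ always refers to the space in which $h$ is said to lie. The letter $d$ denotes a sufficiently large integer independent of $n$, which may be increased finitely many times. We use the terminology of \cite{Hamilton} and the following facts.

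(a) The operators $\pa_t$ and $D$ act on $\cA^l$, and $\chi^2\cA^l\subset\cA^{l+1}$. Since $\nu>0$, functions of class $\cO$ belong to $\cA^1$.

(b) In the variable $\log(x/(1-x))$ the operator $D$ is the ordinary derivative, and $\cA=C_b^\infty(\bT\times\bR)$. By the Littlewood-Paley decomposition this is a tame space. So is $\cA^l$, which is identified with $C^\infty(\bT)^l\times\cA$ by means of $\pa_x^lh$ and the values of the lower derivatives at $x=1/2$.

(c) The usual interpolation, product and composition inequalities hold in $C_b^\infty$, see \cite[Appendix A]{Hormander}. Thus substitution of small elements of $\cA^1$ into a function of class $\cO$ is a smooth tame map into $\cA^1$, and all its derivatives satisfy their tame estimates on one fixed ball. If $\Phi$ is a map of $\bT\times\bR$ which is $C^1$-close to the identity, then it is a diffeomorphism and
$$\|h\circ\Phi^{\pm1}\|_n\leq C_n(\|h\|_n+\|\Phi-\mathrm{id}\|_n\|h\|_1)\qquad(h\in\cA,\ n\geq1).$$

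(d) Let $\varpi=x^p(1-x)^{p'}$ with $p,p'>0$. There is a linear operator $S_{p,p'}$, bounded in each norm of each $\cA^l$, such that $h=S_{p,p'}G$ whenever $\varpi^{-1}D(\varpi h)=G\in\cA$ and $\varpi h\to0$ at both ends. Indeed, integration from $0$ gives
$$h(t,x)=(1-x)^{-p'}\int_0^1s^{p-1}(1-sx)^{p'-1}G(t,sx)\,ds.$$
We use this formula for $x\leq2/3$ and the symmetric one for $x\geq1/3$, and join them by a partition of unity. The two cases we need are $\tilde D$, with $(p,p')=(5/2,\nu+1)$, and $h\mapsto\pa_\theta(\chi h)$, with $(p,p')=(1/2,1/2)$.\\

We look for solutions of (\ref{E}) in the form
\begin{equation}
m=m(x,\mu),\qquad R=r(x,\mu)\big(1+y(\omega t,x)\big),\qquad \omega=\frac{\pi\Omega}{\xi_+(\mu)}, \label{ansatz}
\end{equation}
with $\Omega>0$ and small $y\in\cA^2_e$. The first argument of $y$ is again called $t$. Then
\begin{equation}
\rho=\bar\rho\,(1+y)^{-2}\Big(1+y+\frac{r}{r_x}y_x\Big)^{-1}, \label{rho}
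\end{equation}
and (\ref{EL}), multiplied by $rm_x/w$, becomes $\cE(y,\Omega,\mu)=0$, where
\begin{equation}
\cE=\frac{r^2m_x}{w}\Big(\omega^2\pa_t\frac{y_t}{\sigma\kappa\Gamma}-\frac{2m\fL_\kappa}{r^3(1+y)^2}\Big)+\frac{4\pi r^3(1+y)^2}{w}\pa_x\frac{Pe^{-u}}{\Gamma}. \label{calE}
\end{equation}
Note that $\cE(0,\Omega,\mu)=0$.

\begin{Proposition}\label{PE}
Near $y=0$, $\cE$ is a smooth tame map into $\cA^1_e$. Its derivative $L=L(y,\Omega,\mu)$ with respect to $y$ is
\begin{equation}
Lh=\pa_t(ah_t+bDh)+\tilde D(bh_t-ch_x)+gh, \label{L}
\end{equation}
where $a,b,c,g\in\cA^1$ are smooth tame functions of $(y,\Omega,\mu)$. The function $b$ is odd in $t$ and the others are even. At $y=0$ they are of class $\cO$, and $c=c_\mu(x)>0$, $a=\Omega^2c_\mu$, $b=0$, $g=g_\mu(x)$.
\end{Proposition}

Proof. By Proposition \ref{Peq}, the functions $r^2m_x/w$, $r^3/x^{3/2}$ and $r/(xr_x)$ are positive and of class $\cO$. By (\ref{rho}) and (A1), the quantities $\sigma,\kappa,\Gamma$ and
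$$F=(1-x)^{-\nu-1}Pe^{-u}/\Gamma$$
are functions of class $\cO$ of the further variables $\Omega,y,xy_x,xy_t^2$. The last term of (\ref{calE}) is $(1-x)\pa_xF-(\nu+1)F$ times a function of class $\cO$. Hence $\cE$ is a function of class $\cO$ of $\Omega$ and $y,y_t,y_{tt},y_x,y_{tx},Dy_x$. These all lie in $\cA^1$, and (c) applies.

Put $\mathfrak{l}=m_x\fL$. By Proposition \ref{Plag} we have $w\cE=\pa_t\mathfrak{l}_{y_t}+\pa_x\mathfrak{l}_{y_x}-\mathfrak{l}_y$. This gives (\ref{L}) with
$$wa=\mathfrak{l}_{y_ty_t},\qquad \chi^2wb=\mathfrak{l}_{y_ty_x},\qquad \chi^2wc=-\mathfrak{l}_{y_xy_x},\qquad g=L1.$$
Here $a=\omega^2r^2m_x/(w\sigma\Gamma^3)$. Moreover $\mathfrak{l}_{y_x}=4\pi r^3(1+y)^2Pe^{-u}/\Gamma$ is $(1-x)w$ times a function of class $\cO$ of $\Omega,y,xy_x,xy_t^2$. Differentiation in $y_x$ or $y_t$ produces the factor $x$ needed for $b$ and $c$. At $y=0$ we find
$$\frac{\chi^2c}{a}=\frac{\kappa e^{-2u}}{\omega^2r_x^2}\frac{dP}{d\rho}=\frac1{\omega^2}\Big(\frac{dx}{d\xi}\Big)^2=\frac{\chi^2}{\Omega^2}.\qquad\square$$

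By (d), any $h\in\cA^1$ satisfies
\begin{equation}
ch_x=bh_t+S_{5/2,\nu+1}\big(\pa_t(ah_t+bDh)+gh-Lh\big). \label{gain}
\end{equation}
Therefore $h\in\cA^1$ and $Lh\in\cA^1$ imply $h\in\cA^2$, with a tame estimate.

\section{Analysis of the linearized equation at an equilibrium}

By Proposition \ref{PE},
\begin{equation}
L(0,\Omega,\mu)=\sqrt{c_\mu}\,(\Omega^2\pa_t^2+\cH_\mu)\sqrt{c_\mu},\qquad \cH_\mu=-\Lambda+\bar q_\mu, \label{L0}
\end{equation}
where $\bar q_\mu=(\Lambda\sqrt{c_\mu})/\sqrt{c_\mu}+g_\mu/c_\mu\in\cA$. Near $x=1$ this potential has the form $F_1+(1-x)^\nu F_2$ with $F_1,F_2$ of class $\cO$. So $\mu\mapsto\bar q_\mu$ is analytic with values in $L^\infty$.

We realize $-\Lambda$ in $L^2(w\,dx)$ by its Friedrichs extension. Its eigenfunctions are the Jacobi polynomials, and its eigenvalues are $(j-1)(j+\nu+\frac32)$, $j\geq1$. Integration by parts against polynomials shows that the domain contains the functions of $x$ which belong to $\cA^1$. Every $H$ in the domain satisfies
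\begin{equation}
\chi^2wH_x=\int_0^x(\Lambda H)w\,dx=-\int_x^1(\Lambda H)w\,dx, \label{flux}
\end{equation}
because this holds for polynomials, which form a core.

For functions of $(t,x)$ we put $|H|_n=\sum_{i\leq n}(\pa_t^iH|\pa_t^iH)^{1/2}$. The operator $\alpha^2\pa_t^2-\Lambda$ is understood as the self-adjoint operator which is diagonal on the products of $e^{ikt}$ and Jacobi polynomials. The next proposition says that regularity in time is all that has to be proved.

\begin{Proposition}\label{Preg}
Let $q,G\in\cA$ and $(\alpha^2\pa_t^2-\Lambda+q)H=G$, where $|H|_n<\infty$ for all $n$. Then $H\in\cA^1$. As long as $\alpha$ and $\|q\|_d$ stay bounded,
$$\|H\|_n\leq C_n\big(|H|_{n+d}+\|G\|_{n+d}+\|q\|_{n+d}(|H|_d+\|G\|_d)\big).$$
\end{Proposition}

Proof. Put $F=\Lambda H=\alpha^2H_{tt}+qH-G$, and let $\langle H\rangle_n(x)$ be the norm of $H(\cdot,x)$ in the Sobolev space of order $n$ on $\bT$. Then
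\begin{equation}
\langle F\rangle_n\leq C_n\big(\langle H\rangle_{n+2}+\|q\|_n\langle H\rangle_0+\|G\|_n\big). \label{Fn}
\end{equation}
Let $s\leq1/2$ be the distance to one end, so that $w$ is comparable to $s^\iota$ with $\iota=3/2$ or $\nu$. By (\ref{flux}) and the Schwarz inequality,
$$\langle H_x\rangle_n+\langle H\rangle_n\leq Cs^{-(\iota+1)/2}(|H|_n+|F|_n).$$
Suppose that $\langle H\rangle_n=O(s^{-p})$ for all $n$, where $0\leq p<\iota+1$. Then (\ref{Fn}) and (\ref{flux}) give $\langle H_x\rangle_n=O(s^{-p})$. Integrating from $x=1/2$, we can replace $p$ by $\max(p-\frac12,0)$. Each such step is a tame estimate with a loss of two derivatives, and we reach $p=0$ after a number of steps depending only on $\nu$. Hence all $\pa_t^nH$ and $\pa_t^nH_x$ are bounded, with an estimate of the asserted form.

Next, $D^2H-\chi^2F$ is $DH$ times a polynomial in $x$. So we can exchange $D^2$ for $\pa_t^2$ repeatedly, and obtain in the norms of $\cA$
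$$\|H\|_n\leq C_n\Big(\max_{i\leq n}\sup(|\pa_t^iH|+|\pa_t^iH_x|)+\|H\|_{n-2}+\|q\|_n\|H\|_0+\|G\|_n\Big)$$
for $n\geq2$. Induction on $n$ gives the estimate in $\cA$. Finally $H_x=S_{5/2,\nu+1}F$ gives it in $\cA^1$. $\square$

\begin{Proposition}\label{Pspec}
The spectrum of $\cH_\mu$ consists of simple eigenvalues $\ell_1<\ell_2<\cdots$, which are analytic in $\mu\in\fM$. The normalized eigenfunctions $\Psi_j$ lie in $\cA^1$, and $\psi_j=\Psi_j/\sqrt{c_\mu}$ lies in $\cA^2$. Put $\beta=(2\nu+1)/4$. For fixed $\mu$, and $\alpha$ in a compact subset of $(0,\infty)$, there is $C_0$ such that
\begin{equation}
k\in\bZ\setminus\{0\},\quad|\ell_j-\alpha^2k^2|\leq1\quad\Longrightarrow\quad\big|\alpha|k|-j-\beta\big|\leq C_0/|k|. \label{near}
\end{equation}
\end{Proposition}

Proof. Since $\bar q_\mu$ is bounded, the spectrum is discrete, and $\ell_j=(j+\beta)^2+O(1)$ by the min-max principle. This gives (\ref{near}). The regularity follows from Proposition \ref{Preg} and (\ref{gain}). For two eigenfunctions with the same eigenvalue, $\chi^2w$ times their Wronskian is constant and tends to $0$ at the ends. So the eigenvalues are simple, and analytic perturbation theory applies. $\square$\\

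In the original time the linearized equation is $y_{tt}+\mathcal{L}y=0$, where $\mathcal{L}$ is the pulsation operator of \cite[Section 5]{M16} in our normalization of $t$. By (\ref{L0}) its eigenfunctions are the $\psi_j$ and its eigenvalues are
$$\lambda_j=(\pi/\xi_+)^2\ell_j.$$

\section{Rewriting of the operator $L$ using null coordinates}

Fix $\mu_0\in\fM$ and $\alpha_0>0$. In this section $\mu$ is close to $\mu_0$, the numbers $\alpha,\Omega$ are close to $\alpha_0$, and $0<\delta\leq1$. The function $y$, and the function $f$ introduced below, are small in $\|\cdot\|_d$. Neither the required smallness nor the constants depend on $\delta$.

We let $\theta$ run over the whole circle $\bT$. Then functions of $x$ are even in $\theta$, while $\chi$ is odd. Put
$$\Delta=\sqrt{ac+\chi^2b^2},\qquad Z(y,\Omega,\mu)=\frac{\Delta+\chi b}{c}.$$
We have $Z(0,\Omega,\mu)=\Omega$. The solutions of $dt/d\theta=-Z$ are the sound rays, continued by reflection at the center and at the surface. We wish them to be the level curves of $t+\alpha\theta+f(t,\theta)$, with $f$ periodic in both variables. This means
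\begin{equation}
\cN(y,\Omega,\mu,f):=\frac{\alpha+f_\theta}{1+f_t}-Z(y,\Omega,\mu)=0. \label{N}
\end{equation}

Let $\cB$ be the space of functions on $\bT^2$ whose restrictions to $0<\theta<\pi$ and to $-\pi<\theta<0$ belong to $\cA$. Let $\cB^1$ consist of the continuous $f$ with $f,f_\theta\in\cB$. It is identified with $C^\infty(\bT)\times\{G\in\cB:\int G\,d\theta=0\}$, so both spaces are tame. We denote by $\cB_e$ and $\cB_o^1$ the subspaces of functions which are even, respectively odd, under $(t,\theta)\mapsto(-t,-\theta)$. For $f\in\cB^1_o$, $\cN$ is a smooth tame map into $\cB_e$.

\begin{Proposition}\label{Ptr}
Suppose that
\begin{equation}
\mathrm{dist}(k\alpha,\bZ)\geq\delta/k\qquad(k=1,2,\dots). \label{dio}
\end{equation}
Then the derivative of $\cN$ with respect to $(\Omega,f)$ is a bijection of $\bR\times\cB_o^1$ onto $\cB_e$. The preimage $(\dot\Omega,\dot f)$ of $G$ satisfies $|\dot\Omega|\leq C\|G\|_0$ and
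$$\|\dot f\|_n\leq C_n\delta^{-1}\big(\|G\|_{n+d}+(\|y\|_{n+d}+\|f\|_{n+d})\|G\|_d\big).$$
\end{Proposition}

Proof. Use $t'=t+f(t,\theta)$ in place of $t$, and write $\dot f=F(t',\theta)$. The equation to be solved becomes
$$F_\theta-\alpha F_{t'}=G',\qquad G'(t',\theta)=(1+f_t)(G+Z_\Omega\dot\Omega).$$
The mean of $G'$ vanishes if and only if $\iint(G+Z_\Omega\dot\Omega)(1+f_t)^2dt\,d\theta=0$. Since $Z_\Omega$ is close to $1$, this determines and bounds $\dot\Omega$. The Fourier coefficients of $F$ in $t'$ must be
\begin{equation}
F_k(\theta)=\frac{1}{e^{-2\pi ik\alpha}-1}\int_0^{2\pi}e^{-ik\alpha s}G'_k(\theta+s)\,ds\qquad(k\neq0), \label{coh}
\end{equation}
and $F_0$ must be the odd primitive of $G_0'$. By (\ref{dio}), $\sup|\pa_{t'}^nF|\leq C_n\delta^{-1}\|G'\|_{n+3}$. The other derivatives are estimated from $F_\theta=\alpha F_{t'}+G'$ and $D=\chi\pa_\theta$. We return to $t$ by (c). $\square$\\

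Suppose now that (\ref{N}) holds. Let $f^+$ and $f^-$ be the even and odd parts of $f$ with respect to $\theta$ alone. For $0<\theta<\pi$ define
$$\tau=t+f^+,\qquad \Theta=\theta+\frac{f^-}{\alpha},\qquad X=\sin^2\frac\Theta2,\qquad \Phi(t,x)=(\tau,X).$$
Since $\tau$ is odd and $X$ is even in $t$, composition with $\Phi$ preserves evenness in time.

\begin{Proposition}\label{Pred}
The map $\Phi$ is a diffeomorphism of $\bT\times(0,1)$. Composition with $\Phi^{\pm1}$ acts on $\cA$ and on $\cA^1$, with tame estimates. There are $J,\phi\in\cA^1_e$, bounded below by a positive constant, and $q\in\cA_e$ such that
\begin{equation}
Lh=J\phi\cdot\big((\alpha^2\pa_t^2-\Lambda+q)H\big)\circ\Phi\qquad\mbox{whenever}\quad H\circ\Phi=\phi h. \label{red}
\end{equation}
The norms $\|\cdot\|_n$ of $J,\phi,q$ are at most $C_n(1+\|y\|_{n+d}+\|f\|_{n+d})$. If $y=0$ and $f=0$, then $J=1$, $\phi=\sqrt{c_\mu}$ and $q=\bar q_\mu$.
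\end{Proposition}

The essential point is that $q$ is bounded up to the center and the surface.\\

Proof. Write $\Theta=\theta+\chi z$. As $f^-$ vanishes at $\theta=0,\pi$, fact (d) gives $z=S_{1/2,1/2}(f^-_\theta/\alpha)\in\cA$. The odd and even parts in $\theta$ of the equation $\alpha+f_\theta=Z(1+f_t)$ are
$$c\,\tau_x=\alpha\Delta z_t+b\tau_t,\qquad \alpha c\,\Theta_\theta=\Delta\tau_t+\alpha\chi^2bz_t.$$
The first shows that $\tau-t\in\cA^1$. The second then shows that $\Theta_\theta\in\cA^1$, and so $z=S_{1/2,1/2}(\Theta_\theta-1)\in\cA^1$. Both $\tau-t$ and $z$ are small. The quotients
\begin{align*}
\sqrt{\frac Xx}&=\cos\frac{\chi z}2+\frac{1-x}{\chi}\sin\frac{\chi z}2,\\
\sqrt{\frac{1-X}{1-x}}&=\cos\frac{\chi z}2-\frac{x}{\chi}\sin\frac{\chi z}2
\end{align*}
are entire functions of $(x,z)$. Hence they lie in $\cA^1$ and are close to $1$. In the variables of (b), $\Phi$ is therefore the identity plus a small element of $C_b^\infty$, and (c) applies. The matrix $\pa(\tau,X)/\pa(t,x)$ has entries in $\cA$ and is close to the identity. By the chain rule, $\Phi^{\pm1}$ acts on $\cA^1$ too.

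Put $W(\theta)=\chi w=x^2(1-x)^{\nu+1/2}$. For real test functions $h$,
$$(Lh|h)=\iint\big(-ah_t^2-2\chi bh_th_\theta+ch_\theta^2+gh^2\big)W(\theta)\,d\theta\,dt.$$
The matrix of the principal part of this integral has determinant $-\Delta^2W^2$. In two dimensions this determinant is unchanged by a change of variables. By (\ref{N}) at $\theta$ and at $-\theta$, the null covectors of the matrix are $d\tau\pm\alpha\,d\Theta$. Consequently
$$(Lh|h)=\iint\Big(\phi^2(h_\Theta^2-\alpha^2h_\tau^2)+\frac gJh^2\Big)W(\Theta)\,d\Theta\,d\tau,$$
where
$$\phi^2=\frac{\Delta\,W(\theta)}{\alpha W(\Theta)},\qquad J=\frac{W(\Theta)}{W(\theta)}\big(\tau_t\Theta_\theta-\chi^2\tau_xz_t\big).$$
Both functions lie in $\cA^1$ by the preceding paragraph. Since $L$ is formally symmetric, we obtain (\ref{red}) with
$$q=\frac{(\Lambda-\alpha^2\pa_t^2)\tilde\phi}{\tilde\phi}+\frac{g}{J\phi^2}\circ\Phi^{-1},\qquad\tilde\phi=\phi\circ\Phi^{-1}.$$
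As $\Lambda$ maps $\cA^1$ into $\cA$, we have $q\in\cA$. The estimates follow from these formulas by (c) and (d). $\square$\\

We shall have to remove at most one mode from the kernel. Let $\Pi$ be either $0$ or the orthogonal projection onto the span of $e^{\pm ikt}\Psi_j$ for one pair $(k,j)$, with $\Psi_j$ taken at $\mu_0$. On even functions $\Pi=(\cdot|E)E$, where $E$ is $0$ or the normalized multiple of $\Psi_j\cos kt$. Put
\begin{equation}
v=J\phi\cdot E\circ\Phi\in\cA^1_e,\qquad M=L+(\cdot|v)v. \label{M}
\end{equation}
Since $J$ is the Jacobian of $\Phi$ for the measure $w\,dx\,dt$, formula (\ref{red}) holds for $M$ with $q+\Pi$ in place of $q$.

\begin{Proposition}\label{Pinv}
Assume (\ref{N}), and assume that on the domain of $\alpha^2\pa_t^2-\Lambda$
\begin{equation}
|(\alpha^2\pa_t^2-\Lambda+q+\Pi)H|_0\geq\delta|H|_0. \label{gap}
\end{equation}
Then $M:\cA_e^2\to\cA^1_e$ is bijective, and
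\begin{equation}
\|M^{-1}G\|_n\leq C_n\delta^{-d}\big(\|G\|_{n+d}+(\delta^{-n}+\|y\|_{n+d}+\|f\|_{n+d})\|G\|_d\big). \label{Minv}
\end{equation}
\end{Proposition}

Proof. The operator in (\ref{gap}) is self-adjoint, hence invertible, and it preserves evenness. Its domain contains $\cA^1$, so $M$ is injective. Let $H$ be the preimage of $G'=(G/(J\phi))\circ\Phi^{-1}$. Only $q$ fails to commute with translations in time. Using difference quotients we find successively that $|H|_n<\infty$ and
$$\delta|H|_n\leq C_n\big(|G'|_n+|H|_{n-1}+\|q\|_n|H|_0\big).$$
Insert the interpolation inequality $|H|_{n-1}\leq\eta|H|_n+C_n\eta^{1-n}|H|_0$, with $\eta$ a small multiple of $\delta$. This gives
$$|H|_n\leq C_n\delta^{-2}\big(|G'|_n+(\delta^{-n}+\|q\|_n)|G'|_0\big).$$
Proposition \ref{Preg}, with right-hand side $G'-\Pi H$, estimates $H$ in $\cA^1$. Then $h=(H\circ\Phi)/\phi\in\cA^1$ solves $Mh=G$, and (\ref{gain}) estimates it in $\cA^2$. $\square$

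\section{Approximate solutions and the choice of $\alpha$}

Let $\lambda=\lambda_{j_*}(\mu_0)$ be a positive eigenvalue, and put
$$\alpha_0=\sqrt{\ell_{j_*}(\mu_0)}=\frac{\xi_+\sqrt\lambda}{\pi}.$$
This is the number of oscillations which the mode performs while sound travels from the center to the surface and back. In this section we suppose:\\

(N1)\hspace{5mm}{\bf For $k=0,2,3,\dots$, the number $k^2\lambda$ is not an eigenvalue of $\mathcal{L}$.}\\

(N2)\hspace{5mm}{\bf The number $\alpha_0$ is irrational.}\\

(N3)\hspace{5mm}{\bf The derivative of $\ell_{j_*}=(\xi_+/\pi)^2\lambda_{j_*}$ in $\mu$ does not vanish at $\mu_0$.}\\

We take for $\Pi$ the projection associated with $(1,j_*)$, and write
$$y_1=E/\sqrt{c_{\mu_0}},\qquad v_0=\sqrt{c_{\mu_0}}\,E,\qquad L_0=L(0,\alpha_0,\mu_0),$$
$$L'=\pa_\mu L(0,\alpha_0,\mu_0),\qquad M_0=L_0+(\cdot|v_0)v_0.$$
By (\ref{L0}) and the formula for the derivative of a simple eigenvalue,
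\begin{equation}
L_0y_1=0,\qquad (y_1|v_0)=1,\qquad M_0y_1=v_0,\qquad (L'y_1|y_1)=\ell_{j_*}'(\mu_0)\neq0. \label{trans}
\end{equation}
By (N1), $\alpha_0^2\pa_t^2+\cH_{\mu_0}+\Pi$ is invertible on each single frequency in $t$. In view of Proposition \ref{Preg} and (\ref{gain}), $M_0^{-1}$ is thus defined on the trigonometric polynomials in $t$ which belong to $\cA_e^1$, with values in $\cA^2_e$. If $(G|y_1)=0$, then $(M_0^{-1}G|v_0)=0$, and so $L_0M_0^{-1}G=G$.

Let
$$\alpha=\alpha_0+\ep^2\zeta,\qquad 0\leq\zeta\leq1.$$
We call a formal power series in $\ep$ {\it regular} if the coefficient of $\ep^i$ is a polynomial in $\zeta$ and a trigonometric polynomial in $t$ of degree at most $i$, and is independent of $\zeta$ for $i\leq1$.

\begin{Proposition}\label{Pformal}
The system $\cE=0$, $\cN=0$ has a formal solution consisting of regular series
$$y=\ep y_1+\sum_{i\geq2}\ep^iy_i,\qquad f=\sum_{i\geq1}\ep^if_i,$$
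$$\Omega=\alpha_0+\sum_{i\geq1}\ep^i\Omega_i,\qquad \mu=\mu_0+\sum_{i\geq1}\ep^i\mu_i,$$
with $y_i\in\cA_e^2$, $f_i\in\cB_o^1$ and $\Omega_1=\mu_1=0$.
\end{Proposition}

Proof. Suppose that $y_l$ is known for $l\leq i$, and $f_l,\Omega_l,\mu_l$ for $l<i$. Since $Z(0,\Omega,\mu)=\Omega$, the coefficient of $\ep^i$ in $\cN=0$ reads
$$(\pa_\theta-\alpha_0\pa_t)f_i-\Omega_i=\mbox{known terms}.$$
The mean determines $\Omega_i$, and (\ref{coh}) with (N2) determines $f_i$. Since $\cE(0,\Omega,\mu)=0$, the coefficient of $\ep^{i+1}$ in $\cE=0$ then reads
$$L_0y_{i+1}+\mu_iL'y_1=\mbox{known terms}.$$
By (\ref{trans}) the inner product with $y_1$ determines $\mu_i$, and $M_0^{-1}$ gives $y_{i+1}$. Frequencies add under multiplication, so the series are regular. For $i=1$ the known terms of the first equation contain only the frequencies $\pm1$, whence $\Omega_1=0$. Those of the second then contain only $0,\pm2$, whence $\mu_1=0$. $\square$\\

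Every formula in the proof of Proposition \ref{Pred} can be applied to this formal solution, the compositions being expanded by Taylor's formula in the variables of (b). We obtain a regular series
$$q=\bar q_{\mu_0}+\sum_{i\geq1}\ep^iq_i,\qquad q_i\in\cA_e.$$
We also obtain series for $a,b,c,g,v$, whose coefficients are trigonometric polynomials in $\cA^1$. The same formulas, with Taylor's remainder, give the following.

(e) For each $N$ there is $N'$ with this property. If a true solution of (\ref{N}) agrees with the formal solution up to $O(\ep^{N'})$ in $\|\cdot\|_{N'}$, then its $a,b,c,g,q,v$ agree with their series up to $O(\ep^N)$ in $\|\cdot\|_N$, uniformly in $\zeta$.

We now use the freedom in $\zeta$ to control all the small divisors.

\begin{Proposition}\label{Pgap}
There is $C>0$ such that for every small $\ep>0$ we can choose $\zeta=\zeta(\ep)\in[0,1]$ so that $\mathrm{dist}(k\alpha,\bZ)\geq\ep^2/(10k)$ for all $k\geq1$, and so that
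$$K=\alpha^2\pa_t^2+\cH_{\mu_0}+\Pi+\sum_{i=1}^5\ep^iq_i$$
satisfies $|H|_0\leq C\ep^{-5}|KH|_0$.
\end{Proposition}

Proof. Let $I=[\alpha_0,\alpha_0+\ep^2]$. For $s=(k,j)$ with $k\in\bZ$, $j\geq1$, put
$$H_{s,0}=\frac{e^{ikt}\Psi_j}{\sqrt{2\pi}},\qquad e_{s,0}=\ell_j-\alpha^2k^2.$$
The two pairs $(\pm1,j_*)$ are left out of the discussion. On them the operator $\alpha^2\pa_t^2+\cH_{\mu_0}+\Pi$ has the eigenvalue $1+O(\ep^2)$.

\textbullet\ {\it Separation of the small eigenvalues.} By (N2) we can fix $k_*>20$ with
$$\frac{4C_0}{k_*}<\min_{1\leq l\leq20}\mathrm{dist}(l\alpha_0,\bZ),\qquad \alpha_0k_*^2>2\sup_\zeta\|\pa_\zeta q_2\|_0.$$
By (N1) we can then fix $\eta\in(0,1/2)$ such that, for small $\ep$ and $\alpha\in I$, the inequality $|e_{s,0}|\leq2\eta$ implies $|k|>k_*$. Two distinct pairs $(k,j),(k',j')$ which satisfy this inequality for the same $\alpha$ have $|k-k'|>20$. For otherwise $k$ and $k'$ have the same sign, and (\ref{near}) gives
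$$\big|\alpha(|k|-|k'|)-(j-j')\big|\leq2C_0/k_*,$$
which forces $k=k'$ and $j=j'$. We call $s$ {\it singular} if $|e_{s,0}|\leq\eta$. For each $s$ this happens for $\alpha$ in a subinterval of $I$.

\textbullet\ {\it Approximate eigenfunctions.} For singular $s$ and $1\leq i\leq5$, define $e_{s,i}$ and $H_{s,i}\perp H_{s,0}$ recursively by
\begin{align*}
e_{s,i}&=\sum_{l=1}^i(q_lH_{s,i-l}|H_{s,0}),\\
(\alpha^2\pa_t^2+\cH_{\mu_0}-e_{s,0})H_{s,i}&=\sum_{l=1}^i(e_{s,l}-q_l)H_{s,i-l}.
\end{align*}
Since the series $q$ is regular, only frequencies $k'$ with $|k'-k|\leq i$ occur in $H_{s,i}$. By the separation, the divisors $e_{s',0}-e_{s,0}$ which we meet have modulus at least $\eta$. Their derivatives in $\alpha$ are $O(|k|)$. Hence $e_{s,i}$ and $|H_{s,i}|_0$ are bounded uniformly in $s,\ep,\alpha$. The $e_{s,i}$ are real, because the $q_l$ are real and even in $t$. Put
$$e_s=\sum_{i=0}^5\ep^ie_{s,i},\qquad H_s=\sum_{i=0}^5\ep^iH_{s,i}.$$
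Then $|H_s-H_{s,0}|_0\leq C\ep$ and $|(K-e_s)H_s|_0\leq C\ep^6$. These two functions contain only frequencies within $10$ of $k$. So those belonging to different singular $s$ are orthogonal.

\textbullet\ {\it Choice of $\alpha$.} We have $\pa_\alpha q_1=0$ and $\pa_\alpha q_l=\ep^{-2}\pa_\zeta q_l$. Differentiation of the recursion therefore yields
$$|\pa_\alpha e_s+2\alpha k^2|\leq\|\pa_\zeta q_2\|_0+C\ep|k|.$$
Thus $\pa_\alpha e_s\leq-\alpha_0k^2$ for small $\ep$. The set of $\alpha\in I$ for which $s$ is singular and $|e_s|<\ep^5$ is consequently an interval, of length at most $\ep^4/k^2$. By (\ref{near}) and Lemma \ref{Lar} in the Appendix, some $\alpha\in I$ avoids all these intervals and satisfies the asserted bound on $\mathrm{dist}(k\alpha,\bZ)$.

\textbullet\ {\it The estimate.} Fix this $\alpha$, and let $\Pi'$ be the projection onto the span of the singular $H_{s,0}$. From
$$e_s(H|H_s)=(KH|H_s)-(H|(K-e_s)H_s)$$
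and Bessel's inequality we get
$$|\Pi'H|_0\leq C\ep^{-5}\big(|KH|_0+\ep^6|H|_0\big)+C\ep|H|_0.$$
On the remaining modes,
$$\eta|(1-\Pi')H|_0\leq|(\alpha^2\pa_t^2+\cH_{\mu_0}+\Pi)H|_0\leq|KH|_0+C\ep|H|_0.$$
Combining the two inequalities and absorbing $C\ep|H|_0$, we finish the proof. $\square$\\

From now on $\zeta=\zeta(\ep)$. We sum the series of Proposition \ref{Pformal} by Borel's method: the term of order $i$ is kept only for $\ep\leq\ep^{(i)}$, where $\ep^{(i)}\downarrow0$ fast enough. We obtain families $(y^a,\Omega^a,\mu^a,f^a)$, indexed by $\ep$, which have these series as asymptotic expansions in every norm. Along them $\cE$ and $\cN$ are $O(\ep^N)$ in every norm, for every $N$. No continuity in $\ep$ is needed below.

\section{Framework for the Nash-Moser theorem}

We use the Nash-Moser theorem in the following form \cite[III.1.1.1 and II.3.1.1]{Hamilton}.\\

{\bf Let $\fP$ be a smooth tame map from an open subset of a tame Fr\'echet space into a tame Fr\'echet space. Suppose that the derivative $\fP'(h)$ is bijective for all $h$, and that $(h,G)\mapsto\fP'(h)^{-1}G$ is continuous and tame. Then $\fP$ is locally invertible, and the local inverses are smooth tame.}\\

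The continuity follows from the tame estimates by the resolvent identity, so we shall verify only the estimates.

We shall have (\ref{dio}) and (\ref{gap}) only with $\delta=\ep^6$. In order to absorb the negative powers of $\delta$, we treat all $\ep$ at once and count a factor $\delta^{-1}$ as one derivative.

\begin{Definition}
For a graded space $F$, let $\fF(F)$ be the space of families $h=(h_\ep)_{0<\ep\leq\ep_0}$ in $F$ for which all the norms
$$|||h|||_n=\sup_{0<\ep\leq\ep_0}\ \max_{0\leq i\leq n}\ \ep^{-6i}\|h_\ep\|_{n-i}$$
are finite. Its elements are called negligible families.
\end{Definition}

Thus a family is negligible if it is $O(\ep^N)$ in every norm for every $N$. If $h$ is negligible, then
\begin{equation}
h\cdot\mathbf{1}_{\{\ep>\ep_1\}}\to h\quad\mbox{in}\quad\fF(F)\qquad\mbox{as}\quad\ep_1\to0. \label{cut}
\end{equation}
When we decrease $\ep_0$, families on the smaller interval are extended by zero.

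\begin{Proposition}\label{Pfam}
(i) If $F$ is tame, so is $\fF(F)$.

(ii) Evaluate $\cE$ and $\cN$ at the sum of $(y^a,\Omega^a,\mu^a,f^a)$ and a negligible family. This defines smooth tame maps between spaces of negligible families, in a neighborhood of $0$.

(iii) With such arguments and with $\delta=\ep^6$, an estimate of the form (\ref{Minv}) is a tame estimate for the norms $|||\cdot|||_n$.
\end{Proposition}

Proof. (i) By definition, $F$ is a tame direct summand of a space $\Sigma(B)$ of sequences in a Banach space $B$, with the norms $\sup_ke^{nk}\|b_k\|$. Tame linear maps act tamely on negligible families, so we may take $F=\Sigma(B)$. Then
$$|||b|||_n=\sup_{k,\ep}\ \max(e^k,\ep^{-6})^n\|b_{k,\ep}\|.$$
Group the pairs $(k,\ep)$ according to the integer part of $\log\max(e^k,\ep^{-6})$. This exhibits $\fF(F)$ as a tame direct summand of $\Sigma(B')$, where $B'$ is the Banach space of bounded $B$-valued functions of $(k,\ep)$.

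(ii) Let $\mathcal{G}$ be one of the two maps, and let $p^a$ be the approximate solution. It is bounded in every norm, and $\mathcal{G}(p^a)$ is negligible. By (c), on a fixed ball and uniformly in $\ep$ we have
$$\|\mathcal{G}(p^a+p)-\mathcal{G}(p^a)\|_n\leq C_n\|p\|_{n+d},$$
and $\|\mathcal{G}^{(k)}(p^a+p)(p_1,\dots,p_k)\|_n$ is at most
$$C_{n,k}\Big(\sum_i\|p_i\|_{n+d}\prod_{l\neq i}\|p_l\|_d+\|p\|_{n+d}\prod_l\|p_l\|_d\Big).$$
After multiplication by powers of $\ep^{-6}$, the same inequalities hold for $|||\cdot|||_n$. Smoothness follows from them by Taylor's formula.

(iii) Write $y=y^a+h$ and $f=f^a+\hat f$. Apply (\ref{Minv}) with $n-i$ in place of $n$ and multiply by $\delta^{-i}$. The right-hand side is then at most
$$C_n\big(|||G|||_{n+2d}+(|||h|||_{n+d}+|||\hat f|||_{n+d})\,|||G|||_{2d}\big).\qquad\square$$

\section{Main conclusions}

Assume (A0) and (A1), with any $\gamma>1$. Let $\mu_0\in\fM$, let $\lambda$ be a positive eigenvalue of $\mathcal{L}$ at this equilibrium, and let $\psi$ be an eigenfunction belonging to it. Our first conclusion needs no other hypothesis.

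\begin{Theorem}
Let $T>0$, $t_0\in\bR$ and $Y_1=\psi(x)\cos\sqrt\lambda(t-t_0)$. There is $\ep_0(T)>0$ such that for $|\ep|\leq\ep_0(T)$ the system (\ref{E}) has a solution
$$m=m(x,\mu_0),\qquad R=r(x,\mu_0)(1+y(t,x))\qquad(0\leq t\leq T)$$
for which
$$\sup\big|\pa_t^iD^j\pa_x^l(y-\ep Y_1)\big|\leq C_{ij}\,\ep^2\qquad(i,j\geq0,\quad l=0,1,2).$$
\end{Theorem}

Proof. We solve a periodic problem with a long period, and with a force which acts only outside the given time interval. After a translation and an increase of $T$, it suffices to treat $t_0=0$ on $|t|\leq T$. We keep $\mu=\mu_0$.

Apply Lemma \ref{Lar}, with a fixed small number $\ep'$ as its parameter, to the interval of length $\ep'^2$ which starts at $\xi_+/(2\pi T)$ and to its subintervals $\{\alpha:|\ell_j-\alpha^2k^2|<\ep'^5\}$, $k\neq0$. This is allowed by (\ref{near}). We obtain $\alpha$ and $\delta>0$ such that $\omega_0=\pi\alpha/\xi_+\leq1/T$, (\ref{dio}) holds, and $|\ell_j-\alpha^2k^2|\geq2\delta$ for all $(k,j)$. The only possible exception is one pair $(0,j)$ with $\ell_j=0$. Let $\Pi$ be associated with that pair, or be $0$ if there is none. We use Section 6 with $\alpha_0=\alpha$, and in this proof $L_0,M_0,v_0$ denote $L,M,v$ at $y=0$, $f=0$, $\Omega=\alpha$.

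By Proposition \ref{Ptr}, the Nash-Moser theorem applies to $(y,\Omega,f)\mapsto(y,\cN)$. So (\ref{N}) is solved near $y=0$ by smooth tame functions $\Omega(y),f(y)$ with $\Omega(0)=\alpha$, $f(0)=0$. For $y$ near $0$ we have $\|q-\bar q_{\mu_0}\|_0\leq\delta$, and hence (\ref{gap}).

Take an even $\eta\in C^\infty(\bT)$ with $0\leq\eta\leq1$, equal to $0$ for $|t|\leq2$ and to $1$ for $3\leq|t|\leq\pi$. Put
$$\fP(y)=\cE(y,\Omega(y),\mu_0)+(y|v_0)\eta v_0.$$
Then
$$\fP'(y)=M-(\cdot|v)v+(\cdot|v_0)\eta v_0+\cE_\Omega\,\Omega'(y)$$
differs from $M$ by an operator of rank at most three. By Proposition \ref{Pinv}, it has a tame inverse as soon as a $3\times3$ determinant, continuous in $y$, is different from zero. It is therefore enough to show that $\fP'(0)=L_0+(\cdot|v_0)\eta v_0$ is injective. Let $\fP'(0)h=0$. If $E\neq0$, the inner product with $E/\sqrt{c_{\mu_0}}$ gives $(h|v_0)(\eta E|E)=0$. In either case $(h|v_0)=0$. So $M_0h=0$, and $h=0$.

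Hence $\fP$ has a smooth local inverse. Define $Y\in\cA^2_e$ by
$$Y=(1-\eta(t))\,\psi(x)\cos(\sqrt\lambda\,t/\omega_0)\qquad(|t|\leq\pi),$$
and put $y_\ep=\fP^{-1}(\ep\fP'(0)Y)$. Then $y_\ep=\ep Y+O(\ep^2)$ in $\cA^2$. For $|t|\leq2$ both $L_0Y$ and $\eta$ vanish, so $\cE=0$ there. Finally $\omega=\pi\Omega(y_\ep)/\xi_+=\omega_0+O(\ep)$, and $y_\ep(\omega t,x)$ is the required solution on $|t|\leq T$. $\square$\\

The next theorem is the principal result of this article.

\begin{Theorem}
Suppose that $\lambda$ satisfies (N1), (N2) and (N3). There is $\ep_0>0$ such that for every $0<\ep\leq\ep_0$ there are $\mu_\ep\in\fM$, $\omega_\ep>0$ and a function $y_\ep\in\cA_e^2$, of period $2\pi$ in its first argument, for which
$$m=m(x,\mu_\ep),\qquad R=r(x,\mu_\ep)\big(1+y_\ep(\omega_\ep t,x)\big)$$
solves the Einstein-Euler system (\ref{E}) for all $t\in\bR$. Moreover, for all $n$,
$$|\mu_\ep-\mu_0|+|\omega_\ep-\sqrt\lambda|+\|y_\ep-\ep\psi(x)\cos t\|_n\leq C_n\ep^2.$$
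\end{Theorem}

Proof. We use the notation of Sections 7 and 8, with $\delta=\ep^6$. After rescaling $\ep$ and choosing the sign of $E$, we may assume that $\psi\cos t=y_1$. The unknown is $h\in\fF(\cA^2_e)$, and we set
$$y=y^a+h,\qquad \mu=\mu^a+\ep^{-1}(h|v_0).$$

{\it Step 1. The sound rays.} Put $\Omega=\Omega^a+\hat\Omega$ and $f=f^a+\hat f$, with $\hat\Omega,\hat f$ negligible. By Propositions \ref{Ptr} and \ref{Pfam}, the Nash-Moser theorem applies at the origin to $(h,\hat\Omega,\hat f)\mapsto(h,\cN)$. Let $(0,\cN^a)$ be the image of the origin. By (\ref{cut}), the local inverse is defined at $(h,\cN^a\mathbf{1}_{\{\ep>\ep_1\}})$ if $\ep_1$ is small and $h$ is near $0$. Replace $\ep_0$ by $\ep_1$. We have obtained smooth tame maps $h\mapsto\hat\Omega,\hat f$ such that (\ref{N}) holds for every $\ep$. Define the smooth tame map
$$\fP(h)=\cE(y,\Omega,\mu)\in\fF(\cA^1_e).$$

Given $N'$, we can shrink the neighborhood of $h=0$ so that $h,\hat\Omega,\hat f$ and $\mu-\mu^a$ are uniformly $O(\ep^{N'})$ in $\|\cdot\|_{N'}$. Thus (e) is available for any fixed $N$. In particular
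$$\Big\|q-\bar q_{\mu_0}-\sum_{i=1}^5\ep^iq_i\Big\|_0\leq C\ep^6.$$
After a decrease of $\ep_0$, Proposition \ref{Pgap} gives (\ref{gap}) throughout this neighborhood. So $M$ is invertible and (\ref{Minv}) holds.

{\it Step 2. The derivative of $\fP$.} Put $v_1=\ep^{-1}\cE_\mu$ and $v_2=\ep^{-1}\cE_\Omega$. For each $\ep$,
\begin{equation}
\fP'(h)\dot h=M\dot h-(\dot h|v)v+(\dot h|v_0)v_1+\ep\dot\Omega v_2. \label{DP}
\end{equation}
Here $\dot\Omega$ is the linear functional of $\dot h$ obtained by differentiating (\ref{N}). It is given by Proposition \ref{Ptr} with $G=Z_y\dot h+\ep^{-1}(\dot h|v_0)Z_\mu$. Since $Z_\mu$ vanishes at $y=0$, it is $O(\ep)$. Hence $|\dot\Omega|\leq C\|\dot h\|_d$.

We now fix $d$ and claim that, in the norm $\|\cdot\|_d$,
\begin{equation}
M^{-1}v=y_1+O(\ep),\quad M^{-1}v_1=M_0^{-1}L'y_1+O(\ep),\quad M^{-1}v_2=O(1). \label{claim}
\end{equation}
Take $N=12d+1$, and let $G$ be one of $v,v_1,v_2$. By (e), and because $\cE_\mu$ and $\cE_\Omega$ vanish at $y=0$, we have $G=\sum_{0\leq i<N}\ep^iG_i+O(\ep^N)$ in $\|\cdot\|_N$. The $G_i$ are trigonometric polynomials, with $G_0=v_0$ for $G=v$ and $G_0=L'y_1$ for $G=v_1$. In the same way $M$ has an expansion $M_0+\ep M_1+\cdots$, whose terms map trigonometric polynomials in $\cA_e^2$ to trigonometric polynomials in $\cA_e^1$. So we can define
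$$h_i=M_0^{-1}\Big(G_i-\sum_{l=1}^iM_lh_{i-l}\Big)\qquad(0\leq i<N).$$
These functions are polynomials in $\zeta$, hence bounded uniformly in $\ep$, and
$$\Big\|G-M\sum_{i<N}\ep^ih_i\Big\|_{2d}\leq C\ep^N.$$
By (\ref{Minv}), $\|M^{-1}G-\sum\ep^ih_i\|_d\leq C\delta^{-2d}\ep^N=C\ep$. This proves (\ref{claim}).

{\it Step 3. Inversion.} By (\ref{DP}) and (\ref{claim}), $M^{-1}\fP'(h)$ is the identity plus an operator of finite rank. In the operator norm of $\|\cdot\|_d$ it equals
$$1+(\cdot|v_0)\big(M_0^{-1}L'y_1-y_1\big)+O(\ep).$$
The leading operator is invertible, because by (\ref{trans})
$$1+(M_0^{-1}L'y_1-y_1|v_0)=(L'y_1|y_1)\neq0.$$
So for small $\ep_0$ the equation $\fP'(h)\dot h=G$ has a unique solution for each $\ep$, and
$$\|\dot h\|_d\leq C\|M^{-1}G\|_d\leq C\delta^{-2d}\|G\|_{2d}.$$
This bounds the three scalar coefficients in (\ref{DP}). The functions $v,v_1,v_2$ have norms at most $C_n\ep^{-1}(1+\|y\|_{n+d}+\|f\|_{n+d})$. Move these three terms to the right-hand side and apply (\ref{Minv}). We obtain for $\dot h$ an estimate of the form (\ref{Minv}), with a larger $d$. By Proposition \ref{Pfam}, $\fP'(h)^{-1}$ is tame.

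{\it Step 4. Conclusion.} By the Nash-Moser theorem, the range of $\fP$ contains a neighborhood of $\fP(0)$. By (\ref{cut}) it contains $\fP(0)\mathbf{1}_{\{\ep>\ep_2\}}$ for some $\ep_2>0$. Thus a negligible $h$ solves $\cE=0$ for every $\ep\leq\ep_2$. The estimates follow from Proposition \ref{Pformal} and (\ref{ansatz}), since $\Omega_1=\mu_1=0$. $\square$\\

{\bf Remark 1.} The density and the metric inside the star are periodic together with $R$. By (\ref{rho}) and $y\in\cA^2$ we have
$$\rho=C(t)(r_+-r)^{1/(\gamma-1)}(1+O(r_+-r))$$
with $C(t)$ smooth and positive. So the physical vacuum condition holds at all times.\\

{\bf Remark 2.} The solutions of both theorems are $C^\infty$ in $(t,x)$ up to the center, and also up to the surface if $\nu$ is an integer. To see this, suppose that $y\in\cA^l$ near the end in question, where $l\geq2$. Near $x=0$, equation (\ref{calE}) gives $Pe^{-u}/\Gamma\in\cA^{l+1}$, while $\Gamma^2-1\in x\cA^l\subset\cA^{l+1}$. So $\rho\in\cA^{l+1}$, and
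$$(1+y)^3=3r^{-3}\int_0^x(\bar\rho/\rho)r^2r_x\,dx\in\cA^{l+1}.$$
Near $x=1$, for integer $\nu$, both $u$ and $\sigma-1$ lie in $(1-x)\cA^{l-1}\subset\cA^l$. Then (\ref{calE}) gives $\pa_x(Pe^{-u}/\Gamma)\in(1-x)^\nu\cA^l$. Integration yields $P/(1-x)^{\nu+1}\in\cA^l$, and hence $y_x\in\cA^l$.\\

{\bf Remark 3.} In Theorem 2 the total mass is $m_+(\mu_0)+O(\ep^2)$, and we do not prescribe it exactly. We assert neither the continuity of the solutions in $\ep$ nor their stability.

\section{Verification of the conditions (N1)--(N3)}

It remains to show that Theorem 2 applies to realistic stars.

\begin{Proposition}\label{Pcount}
Let $I\subset\fM$ be an open interval, and suppose that $\lambda_n(\mu)\leq0$ for some $\mu\in I$. Then $\lambda_n(\mu)$ satisfies (N1)--(N3) at all but countably many of the points $\mu\in I$ where it is positive.
\end{Proposition}

Proof. We may assume that $\ell_n$ is positive somewhere on $I$. Then it is a non-constant analytic function which vanishes at some $\mu_*\in I$. Hence (N2) and (N3) fail only on a countable set. For $j\neq n$ the analytic function $k^2\ell_n-\ell_j$ is not zero at $\mu_*$, because the eigenvalues are simple. So it has countably many zeros at most. For $j=n$ and $k\neq1$ it has no zero where $\ell_n>0$. This settles (N1). $\square$

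\begin{Theorem}
Assume (A0), (A1), and that $dP/d\rho$ has a positive limit as $\rho\to\infty$. Assume that every equilibrium is short, which is the case if $4/3<\gamma<2$. Then, for all central densities outside a countable set, the conclusion of Theorem 2 holds for every positive eigenvalue.
\end{Theorem}

For the shortness see \cite{M98} and \cite[Proposition 4]{M16}. The equation of state for neutron stars in \cite[Section 3]{M16} has $\gamma=5/3$ and $dP/d\rho\to1/3$, so it is covered.\\

Proof. Here $\fM=(0,\infty)$. By Proposition \ref{Pcount} it suffices to show that, for each $n$, we have $\lambda_n(\mu)\leq0$ when $\mu$ is large. This instability at high density is known under similar hypotheses, see \cite{HL}. We include a proof under ours, based on the classical spiral structure of the equilibria.

The derivative of the equilibria in $\mu$ at fixed $m$ gives a solution of $\mathcal{L}y=0$ on $0<r<r_+$, namely
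$$y=-\frac{1}{4\pi r^3\bar\rho}\Big(\frac{\pa m}{\pa\mu}\Big)_r.$$
Suppose that it changes sign $n+1$ times. Its restrictions to the intervals between these zeros give $n$ test functions, on whose span the quadratic form of $\mathcal{L}$ vanishes. Then $\lambda_n\leq0$ by the min-max principle. So we have to count the changes of sign of $(\pa m/\pa\mu)_r$.

Let $s\in(0,1]$ be the limit of $dP/d\rho$, and let $\rho_c$ be the central density. The variables $\hat r=\sqrt{\rho_c}\,r$, $\hat m=\sqrt{\rho_c}\,m$, $\hat u=u-\mu$ satisfy the differential equations (\ref{TOV}) with $\hat\rho=\rho/\rho_c$ and $\hat P=P/\rho_c$. Since $d\log\rho/du\to(1+s)/s$, we have
$$\hat\rho\to e^{(1+s)\hat u/s},\qquad \hat P\to se^{(1+s)\hat u/s}\qquad(\mu\to\infty)$$
locally in $C^1$ as functions of $\hat u$. By the integral form of (\ref{TOV}), the solution and its derivative in the central value converge, locally uniformly in $\hat r$, to those for the law $P=s\rho$.

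For this law put $\mathsf{X}=m/r$ and $\mathsf{Y}=4\pi r^2\rho$. A change of the central value is a dilation. So the derivative of $m$ in the central value is a positive multiple of $r\,dm/dr-m=r(\mathsf{Y}-\mathsf{X})$. We have
$$r\frac{d\mathsf{X}}{dr}=\mathsf{Y}-\mathsf{X},\qquad r\frac{d\mathsf{Y}}{dr}=\mathsf{Y}\Big(2-\frac{1+s}{s}\,\frac{\mathsf{X}+s\mathsf{Y}}{1-2\mathsf{X}}\Big).$$
The density decreases outwards, so $0<\mathsf{Y}\leq3\mathsf{X}$, and $\mathsf{X}\leq4/9$ by Buchdahl's inequality \cite{Buchdahl}. Hence the orbit exists for all $r$ and is bounded.

Suppose that $\mathsf{Y}-\mathsf{X}$ changed sign only finitely often. Then $\mathsf{X}$ would converge. The limit set of the orbit, being invariant, would be a single rest point. It cannot be the origin, near which $\mathsf{Y}$ increases. The only other rest point is $\mathsf{X}=\mathsf{Y}=2s/(s^2+6s+1)$. There the linearization has trace $-(1+3s)/(1+s)$ and determinant $2(s^2+6s+1)/(1+s)^2$. Its discriminant $(s^2-42s-7)/(1+s)^2$ is negative, so the point is a focus. An orbit converging to it crosses the line $\mathsf{Y}=\mathsf{X}$ infinitely often, which is a contradiction.

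Therefore the number of changes of sign of $(\pa m/\pa\mu)_r$ tends to infinity with $\mu$. $\square$\\

We do not know whether the conclusion of Theorem 2 holds at the exceptional central densities. Theorem 1 does apply to them.

\bigskip

\noindent{\bf\Large Appendix}\\

We prove the arithmetic lemma used in Proposition \ref{Pgap} and in Theorem 1.

\begin{Lemma}\label{Lar}
Let $C_0\geq1$ and $\beta\in\bR$, let $\ep>0$ be sufficiently small in terms of $C_0$, and let $I$ be a closed interval of length $\ep^2$. For integers $k\neq0$ and $j$, let $B_{kj}\subset I$ be an interval, possibly empty, of length at most $\ep^4/k^2$, on which $\big|\alpha|k|-j-\beta\big|\leq C_0/|k|$. Then there is $\alpha\in I$, outside all the $B_{kj}$, such that
$$\mathrm{dist}(k\alpha,\bZ)\geq\frac{\ep^2}{10k}\qquad(k=1,2,\dots).$$
\end{Lemma}

Proof. Put $\varrho=1/(2\ep)$. We construct closed intervals $I=I_0\supset I_1\supset\cdots$ with $|I_i|=\ep^2\varrho^{-2i}$, such that all the requirements with $|k|<\varrho^i$ hold on $I_i$. Their common point is the desired $\alpha$. Suppose that $I_i$ is given, and put $Q=\varrho^i$.

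Remove from $I_i$ the points at distance less than $|I_i|/10$ from a fraction with denominator less than $\varrho Q$. Distinct fractions of this kind are more than $(\varrho Q)^{-2}=4|I_i|$ apart. So at most one of them matters, and there remains a closed interval $I'$ of length at least $2|I_i|/5$. On $I'$ the bound on $\mathrm{dist}(k\alpha,\bZ)$ holds for all $k<\varrho Q$.

Fix $\alpha'\in I'$. If $B_{kj}$ meets $I'$ and $Q\leq|k|<\varrho Q$, then $(|k|,j)$ lies in the convex set
$$\{(p,p')\ :\ Q\leq p<\varrho Q,\quad|\alpha'p-p'-\beta|\leq2C_0/Q\},$$
whose area is at most $4C_0\varrho$. Let $N$ be the number of lattice points in this set. If they are not on one line, Pick's formula gives $N\leq8C_0\varrho+2$. If they are on one line and $N\geq2$, they form an arithmetic progression with some step $(k_0,j_0)$, and
$$(N-1)|k_0|<\varrho Q,\qquad(N-1)|\alpha'k_0-j_0|\leq4C_0/Q.$$
For $k_0=0$ this gives $N-1\leq4C_0$. For $k_0\neq0$ we have $|k_0||\alpha'k_0-j_0|\geq\ep^2/10$, so that $(N-1)^2\leq40C_0\varrho\,\ep^{-2}$. In every case $N\leq C\ep^{-3/2}$, with $C$ depending only on $C_0$.

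Thus we have to remove from $I'$ at most $2N$ intervals, each of length at most $\ep^2|I_i|$. Their total length is $O(\ep^{1/2})|I_i|$. What remains has at most $2N+1$ components, so one of them has length at least $\ep^{3/2}|I_i|/C'$. For small $\ep$ this exceeds $4\ep^2|I_i|=|I_i|/\varrho^2$. We choose $I_{i+1}$ inside that component. $\square$

\end{document}
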